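\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{questions}{Questions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Opw}{\mathrm{Op}^{\mathrm{w}}}

\title{The Sharp Hausdorff--Young Inequality on Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in the Hausdorff--Young inequality on the Heisenberg group, and on every simply connected solvable Lie group $G$, for all $1<p<2$. It equals the Babenko--Beckner constant of $\R^{\dim G}$. On a connected semisimple Lie group with finite centre and maximal compact subgroup $K$, it equals the constant of $\R^{\dim G/K}$. We also answer a question of Cowling, Martini, M\"uller and Parcet: on every Lie group, the best constant for functions supported in a shrinking neighbourhood of the identity tends to that of $\R^{\dim G}$.

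The proofs combine a Gaussian localization inequality in noncommutative $L^q$-spaces with positive definite multipliers, which provide a substitute for translations in frequency. As applications we obtain a sharp Schatten class bound for the Weyl quantization and an entropic uncertainty principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $1<p<2$ and $q=p/(p-1)$. The Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}\,dx$ on $\R^n$ satisfies
\begin{equation}\label{eq:BB}
\|\widehat f\|_q\le B_p^{\,n}\,\|f\|_p,\qquad B_p:=\bigl(p^{1/p}\,q^{-1/q}\bigr)^{1/2}<1,
\end{equation}
with equality for real Gaussians. This was proved by Babenko \cite{Ba} when $q$ is an even integer and by Beckner \cite{Be} in general. Two symmetries of \eqref{eq:BB} matter for us:
\begin{itemize}
\item[--] Frequency translations: neither side changes if $f$ is multiplied by $e^{i\eta\cdot x}$.
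\item[--] Automorphisms: the quotient $\|\widehat f\|_q/\|f\|_p$ does not change if $f$ is composed with an invertible linear map.
\end{itemize}

The inequality $\|\widehat f\|_q\le\|f\|_p$ holds on every locally compact group $G$, by Kunze \cite{Ku} in the unimodular case and by Terp \cite{T} in general. Let $H_p(G)\le1$ denote its best constant. The study of $H_p(G)$ goes back to Russo \cite{Ru} and Fournier \cite{Fou}. Klein and Russo \cite{KR} showed that the Heisenberg group satisfies $H_p(\Heis_k)=B_p^{2k+1}$ when $q$ is an even integer. For such $q$ the norm $\|\widehat f\|_q$ can be written in terms of convolutions, and so it is controlled by Young's inequality, whose constant on Lie groups was studied further by Nielsen \cite{N} and Satomi \cite{Sa}. For other exponents, Baklouti, Smaoui and Ludwig \cite{BSL} obtained $H_p(G)\le B_p^{n-d/2}$ on simply connected nilpotent groups of dimension $n$ whose generic coadjoint orbits have dimension $d$; see also Inoue \cite{In}. On $\Heis_k$ this gives the exponent $k+1$ in place of $2k+1$.

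A second line of work concerns the best constant $H_p(G;U)$ for functions supported in a small neighbourhood $U$ of the identity. On the torus $\mathbb T^n$ it tends to $B_p^n$ as $U$ shrinks, by results of Andersson, Sj\"olin and Kamaly \cite{A,Sj,Ka}. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved that
\begin{equation}\label{eq:lower}
H_p(G;U)\ge B_p^{\dim G}\quad\text{for every Lie group $G$ and every neighbourhood $U$ of $e$.}
\end{equation}
They obtained matching upper bounds for central functions with shrinking support on compact Lie groups and for polyradial functions on $\Heis_k$, and they asked whether \eqref{eq:lower} is always sharp in the limit. For even $q$, an affirmative answer follows from the local Young inequality of Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF}. To our knowledge, the following questions have remained open for all other $q$.

\begin{questions}
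Let $1<p<2$.
\begin{itemize}
\item[(Q1)] Does $H_p(G;U)$ tend to $B_p^{\dim G}$ as $U$ shrinks to $e$, for every Lie group $G$?
\item[(Q2)] Is $H_p(G)=B_p^{\dim G}$ for the Heisenberg group, and for all simply connected nilpotent or solvable Lie groups?
\item[(Q3)] What is $H_p(G)$ for a noncompact semisimple Lie group, such as $\mathrm{SL}(2,\R)$?
\end{itemize}
\end{questions}

We answer (Q1) and (Q2) affirmatively in Theorems \ref{thm:local} and \ref{thm:solv}. Theorem \ref{thm:ss} answers (Q3) for connected groups with finite centre: if $K$ is a maximal compact subgroup, then
\[
H_p(G)=B_p^{\dim G/K}.
\]
There are three obstacles to carrying over a Euclidean proof.
\begin{itemize}
\item[--] The transform $\widehat f$ is operator-valued, so the scalar inequalities behind \eqref{eq:BB} are not available.
\item[--] The dual of $G$ has no translations in general. Multiplication by $e^{i\eta\cdot\log g}$ is not an isometry for $\|\widehat f\|_q$, and $G$ may have no nontrivial characters.
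\item[--] A function with small support can oscillate arbitrarily fast, so one cannot replace the group law on its support by vector addition.
\end{itemize}

For the first obstacle we show that Janson's flow \cite{J} for complex hypercontractivity is monotone for functions with values in a noncommutative $L^q$-space. The required Hessian estimate is a complex counterpart of the convexity inequalities of Ball, Carlen and Lieb \cite{BCL} and of Ricard and Xu \cite{RX}. It allows us to localize $f$ by Gaussian windows without loss, provided that the norm is invariant under frequency translations at the scale of the window.

For the second obstacle we use positive definite multipliers, which for the local result we estimate in the midpoint coordinates of the Weyl calculus of Federico, Rottensteiner and Ruzhansky \cite{FRR}. Among the quantizations introduced in \cite{MR}, they single out the one which reads a kernel at the midpoint defined by $\tau(g)=\exp(\frac12\log g)$, because it is symmetric and commutes with automorphisms. We read the matrix coefficient of a wave packet in the same way. The symmetry of the midpoint makes the amplitude even and the phase odd, and it follows that a plane wave agrees with a positive definite function up to an error $O(\rho)$ on a ball of radius $\rho$. These errors are summable over dyadic scales and do not depend on the oscillation of $f$, which removes the third obstacle. Induction on scales with Gaussian weights is also the method of \cite{BBBCF}. On graded groups, invariance under dilations then turns the local result into a global one.

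We do not determine $H_p(G)$ for semisimple groups with infinite centre, and we do not study extremizers.

The paper is organized as follows. Section \ref{sec:prelim} collects the facts we need about the Fourier transform, midpoints and contractions. Section \ref{sec:loc} proves the localization inequality. Section \ref{sec:local} answers (Q1), and (Q2) for graded groups. Section \ref{sec:global} treats solvable and semisimple groups. Section \ref{sec:appl} contains applications.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and state the published results on which the proofs rest. Throughout, $1<p<2$ and $q=p/(p-1)$, so that $p/q=p-1=1/(q-1)$. The conjugate of an exponent $s$ is denoted by $s'$. Lie groups are second countable and carry a left Haar measure, with modular function $\Delta$.

\subsection{The group Fourier transform}

Let $\lambda(f)v=f*v$ on $L^2(G)$. Then $\lambda(f)^*=\lambda(f^*)$, where $f^*(g)=\Delta(g)^{-1}\overline{f(g^{-1})}$. Let $\M$ be the von Neumann algebra generated by these operators, and let $\omega$ be its Plancherel weight, for which $\omega(\lambda(f)^*b\,\lambda(f))=\langle bf,f\rangle$ when $0\le b\in\M$.

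For $f\in C_c(G)$ and $2\le s<\infty$, the closure of $\lambda(f)\Delta^{1/s}$ lies in the Connes--Hilsum space $L^s(\M)$. We denote its norm by $\|\widehat f\|_s$. If $G$ is unimodular, then $\omega$ is a trace and $\|\widehat f\|_s^s=\omega(|\lambda(f)|^s)$. If $G$ is also of type I, this equals $\int_{\widehat G}\operatorname{Tr}|\pi(f)|^s\,d\mu(\pi)$, where $\mu$ is the Plancherel measure. We use the following facts.
\begin{itemize}
\item[(F1)] $\|\widehat f\|_s\le\|f\|_{s'}$, with equality for $s=2$, and $\|\widehat f\|_s$ is invariant under left translations of $f$ \cite{T}.
\item[(F2)] If $\frac1r=\frac1s+\frac1q\le\frac12$, then $\|\widehat{v*f}\|_r\le\|\widehat v\|_s\,\|(\Delta^{-1/s}f)^{\wedge}\|_q$. This is H\"older's inequality combined with $\Delta^c\lambda(f)\Delta^{-c}=\lambda(\Delta^cf)$ \cite{T}.
\item[(F3)] Identify elements of $\M$ with their convolution kernels. For $2<s<\infty$, the complex interpolation space $[\M,L^2(G)]_{2/s}$ is isometrically the completion $\F L^s(G)$ of $C_c(G)$ in the norm $\|\widehat f\|_s$ \cite{Iz,Ca}. We put $\F L^2(G)=L^2(G)$.
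\end{itemize}

Let $m$ be a continuous positive definite function with $m(e)=1$. Multiplication by $m$ is a contraction on $\M$ \cite{DH} and on $L^2(G)$. Hence (F3) gives
\begin{equation}\label{eq:pd}
\|\widehat{mf}\|_q\le\|\widehat f\|_q .
\end{equation}
Next, let $a=\lambda(f)$ have the polar decomposition $V|a|$. Applying (F3) to the analytic family $V|a|^{qz/2}$, cut off to $|a|\ge\epsilon$, and letting $\epsilon\to0$, we get
\begin{equation}\label{eq:ALT}
\|\widehat f\|_q^q\le\omega(|a|^q)=\bigl\langle(aa^*)^{q/2-1}f,f\bigr\rangle,
\end{equation}
with equality if $G$ is unimodular.

For an open set $U\subseteq G$ we define
\[
H_p(G;U):=\sup\bigl\{\|\widehat f\|_q/\|f\|_p: 0\ne f\in C_c(U)\bigr\},\qquad H_p(G):=H_p(G;G).
\]
The quotient does not depend on the normalization of the Haar measure. It is therefore invariant under automorphisms of $G$.

\subsection{Midpoint coordinates}

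On a graded group, the Weyl quantization of \cite{FRR} associates with a symbol $\sigma$, whose convolution kernel is $\kappa$, the operator
\[
\Opw(\sigma)f(x)=\int_G\kappa\bigl(x\,\tau(y^{-1}x)^{-1},\,y^{-1}x\bigr)f(y)\,dy,\qquad \tau(g)=\exp\bigl(\tfrac12\log g\bigr).
\]
The function $\tau$ is defined near $e$ on any Lie group. It satisfies $\tau(g^{-1})=\tau(g)^{-1}$ and commutes with automorphisms, in particular with inner ones. Consequently the points $x=\tau(g)z$ and $y=\tau(g)^{-1}z$ have the midpoint $x\,\tau(y^{-1}x)^{-1}=z$.

For $\psi\in C_c^\infty(G)$ with $\|\psi\|_2=1$, the function $m_\psi(g)=\int\psi(gz)\overline{\psi(z)}\,dz$ is positive definite and $m_\psi(e)=1$. For $g$ near $e$, integration over the midpoint gives
\begin{equation}\label{eq:wigner}
m_\psi(g)=\int_G\psi\bigl(\tau(g)z\bigr)\,\overline{\psi\bigl(\tau(g)^{-1}z\bigr)}\,dz .
\end{equation}
Multipliers of this type also occur in the Wick quantization of \cite{BFF}.

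\subsection{Contractions}

Let $L$ be a closed subgroup of codimension $d$, with Lie algebra $\mathfrak l$, and let $\mathfrak p$ be a complement of $\mathfrak l$ in $\g$. Put $G_0=\mathfrak p\rtimes L$, where $L$ acts on $\mathfrak p\cong\g/\mathfrak l$ by the adjoint action. The map $\iota_\varepsilon(X,l)=\exp(\varepsilon X)\,l$ is a diffeomorphism near any given compact subset of $G_0$ when $\varepsilon$ is small. As $\varepsilon\to0$, the pullbacks under $\iota_\varepsilon$ of the product, the inversion, the density $\varepsilon^{-d}dg$ and the modular function converge locally uniformly to those of $G_0$. This fixes the Haar measure of $G_0$.

For $\varphi\in C_c(G_0)$ let $\varphi_\varepsilon=\varepsilon^{-d/p}\varphi\circ\iota_\varepsilon^{-1}$, so that $\|\varphi_\varepsilon\|_p\to\|\varphi\|_p$. We say that a family $h_\varepsilon\in C_c(G)$ is \emph{asymptotic to} $h\in L^p(G_0)$ if for every $c>0$ there is $\varphi\in C_c(G_0)$ with $\|h-\varphi\|_p<c$ and $\limsup\|h_\varepsilon-\varphi_\varepsilon\|_p<c$. Then $\|h_\varepsilon\|_p\to\|h\|_p$.

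\begin{lemma}\label{lem:contr}
Suppose that $G_0$ is unimodular and that $h_\varepsilon$ is asymptotic to $h$. Then $\limsup_{\varepsilon\to0}\|\widehat{h_\varepsilon}\|_q\le\|\widehat h\|_q$. If $G$ is also unimodular, then $\|\widehat{h_\varepsilon}\|_q\to\|\widehat h\|_q$.
\end{lemma}

\begin{proof}
By (F1) we may assume that $h=\varphi\in C_c(G_0)$ and $h_\varepsilon=\varphi_\varepsilon$. The functions $k_\varepsilon=\varepsilon^{-d}\varphi\circ\iota_\varepsilon^{-1}$ are bounded in $L^1(G)$, so the operators $a_\varepsilon=\lambda(k_\varepsilon)$ are uniformly bounded. Let $\mu_\varepsilon$ be the spectral measure of $a_\varepsilon a_\varepsilon^*$ at the vector $\varepsilon^{d/2}k_\varepsilon$. Its moments are
\[
\varepsilon^d\bigl\langle(k_\varepsilon*k_\varepsilon^*)^{*j}*k_\varepsilon,\,k_\varepsilon\bigr\rangle,\qquad j\ge0 .
\]
In the coordinates $\iota_\varepsilon$ these are integrals over a fixed compact set, and the integrands converge uniformly. The limits are the moments of the corresponding measure $\mu_0$ for $\varphi$ on $G_0$. All these measures are supported in one compact interval, so $\mu_\varepsilon\to\mu_0$ weakly. Hence
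\[
\omega\bigl(|\lambda(\varphi_\varepsilon)|^q\bigr)=\int t^{q/2-1}\,d\mu_\varepsilon(t)\longrightarrow\int t^{q/2-1}\,d\mu_0(t)=\|\widehat\varphi\|_q^q,
\]
and \eqref{eq:ALT} gives both assertions.
\end{proof}

\section{Gaussian localization}\label{sec:loc}

In this section we prove the inequality which lets us cut a function into Gaussian pieces without losing a constant. No group is involved.

\subsection{The Hessian of the noncommutative $L^q$-norm}

Let $\mathcal N$ be a von Neumann algebra with a finite faithful normal trace $\tr$, and put $\Psi(A)=\tr|A|^q$. Derivatives of $\Psi$ are taken in the real sense.

\begin{lemma}\label{lem:hess}
The function $\Psi$ is of class $C^2$ on every finite-dimensional subspace of $\mathcal N$. For $A,B\in\mathcal N$, the number
\[
D(A,B):=\Psi''(A)[B,B]-(p-1)\,\Psi''(A)[iB,iB]
\]
is nonnegative, and
\begin{equation}\label{eq:hess}
\Bigl(1-\frac pq\Bigr)\bigl(\Psi'(A)[B]\bigr)^2\le\Psi(A)\,D(A,B).
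\end{equation}
\end{lemma}

\begin{proof}
We work in $M_2(\mathcal N)$ with the trace $\frac12\operatorname{Tr}\otimes\tr$, again denoted by $\tr$, and with its $L^2$ inner product. Put
\[
\tilde A=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad \Gamma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Then $\Psi(A)=\tr|\tilde A|^q$, $\Gamma\tilde A=-\tilde A\Gamma$ and $\widetilde{iB}=i\Gamma\tilde B$. Let $\mathsf L$ and $\mathsf R$ be left and right multiplication by $\tilde A$. They are commuting bounded self-adjoint operators on $L^2$.

For a real polynomial $F$, the first two derivatives of $t\mapsto\tr F(\tilde A+t\tilde B)$ at $0$ are
\[
\langle F'(\tilde A),\tilde B\rangle\quad\text{and}\quad\bigl\langle (F')^{[1]}(\mathsf L,\mathsf R)\tilde B,\tilde B\bigr\rangle,
\]
where $(F')^{[1]}$ is the divided difference of $F'$. They are controlled by $\sup|F'|$ and $\sup|F''|$ on $[-\|A\|,\|A\|]$. Since $q>2$, we can approximate $|t|^q$ by polynomials in $C^2$ on compact intervals. It follows that $\Psi$ is $C^2$ and
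\[
\Psi'(A)[B]=q\langle\phi(\tilde A),\tilde B\rangle,\qquad \Psi''(A)[B,B]=q\langle k(\mathsf L,\mathsf R)\tilde B,\tilde B\rangle,
\]
where $\phi(t)=|t|^{q-2}t$ and $k(s,t)=\frac{\phi(s)-\phi(t)}{s-t}$. Left multiplication by $\Gamma$ is unitary, anticommutes with $\mathsf L$ and commutes with $\mathsf R$. Therefore
\[
D(A,B)=q\langle\ell(\mathsf L,\mathsf R)\tilde B,\tilde B\rangle,\qquad \ell(s,t):=k(s,t)-(p-1)\,k(-s,t).
\]

We claim that $\ell\ge0$ on $\R^2$. For $a>b\ge0$ we have
\begin{equation}\label{eq:scalar}
\frac{a^{q-1}+b^{q-1}}{a+b}\ \le\ \frac{a^{q-1}-b^{q-1}}{a-b}\ \le\ (q-1)\,\frac{a^{q-1}+b^{q-1}}{a+b}.
\end{equation}The left inequality is equivalent to $ab(a^{q-2}-b^{q-2})\ge0$. For the right one, let $\mathbb E$ denote the mean over $t\in[b,a]$, so that the middle term is $(q-1)\,\mathbb E\,t^{q-2}$. Chebyshev's inequality for increasing functions and the convexity of $t^{q-1}$ give
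\[
\mathbb E\,t^{q-2}\cdot\frac{a+b}2\le\mathbb E\,t^{q-1}\le\frac{a^{q-1}+b^{q-1}}2 .
\]
This proves \eqref{eq:scalar}. Its left half gives $\ell(s,t)\ge0$ when $st\ge0$, because $p-1<1$. Its right half gives $\ell(s,t)\ge0$ when $st\le0$, because $(p-1)(q-1)=1$. Thus $\ell(\mathsf L,\mathsf R)$ is a positive operator and $D\ge0$.

Finally, $\ell(t,t)=(q-p)|t|^{q-2}$, and $\mathsf L$ and $\mathsf R$ agree on functions of $\tilde A$. Hence $\ell(\mathsf L,\mathsf R)\tilde A=(q-p)\phi(\tilde A)$. The Cauchy--Schwarz inequality for the form of $\ell(\mathsf L,\mathsf R)$, applied to $\tilde A$ and $\tilde B$, reads
\[
\Bigl(\frac{q-p}q\,\Psi'(A)[B]\Bigr)^2\le(q-p)\,\Psi(A)\cdot\frac{D(A,B)}q .
\]
This is \eqref{eq:hess}.
\end{proof}

\subsection{The localization inequality}

Let $\gamma_t$ be the centred Gaussian probability measure on $\R^d$ with covariance $tI$. For $\beta>0$ and $u\in\R^d$ we define the windows
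\[
w_{\beta,u}(x):=\Bigl(\frac{p\beta}{2\pi}\Bigr)^{d/(2p)}e^{-\beta|x-u|^2/2}.
\]
The integral of $w_{\beta,u}(x)^p$ in either $x$ or $u$ equals $1$. Moreover,
\begin{equation}\label{eq:semigroup}
w_{\beta,u}\,w_{\beta,v}=c_\beta(u-v)\,w_{2\beta,(u+v)/2},
\end{equation}
where $c_\beta$ is a positive Gaussian with $\int c_\beta^p=1$.

\begin{proposition}\label{prop:loc}
Let $\mathcal N$ be a von Neumann algebra with separable predual, let $E\subset\R^d$ be compact, and let $T:C(E)\to L^q(\mathcal N)$ be bounded and complex linear. Then for every $\beta>0$
\begin{equation}\label{eq:loc}
\Bigl(\int_{\R^d}\bigl\|T(e^{i\eta\cdot x})\bigr\|_q^q\,d\gamma_{\beta/q}(\eta)\Bigr)^{1/q}\le\Bigl(\int_{\R^d}\bigl\|T(w_{\beta,u})\bigr\|_q^p\,du\Bigr)^{1/p}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} Let $(\chi_j)$ be a finite partition of unity on $E$, and let $x_j\in\supp\chi_j$. The operators $m\mapsto\sum_jm(x_j)T(\chi_j)$ have norm at most $\|T\|$, and they converge strongly to $T$ as the supports shrink. By dominated convergence, we may assume that $Tm=\sum_jm(x_j)A_j$ is a finite sum. Both sides of \eqref{eq:loc} are then continuous in the $A_j$.

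By Haagerup's reduction theorem \cite{HJX}, $L^q(\mathcal N)$ embeds isometrically into the closure of an increasing union of $L^q$-spaces of algebras with finite traces. We may therefore assume that $\mathcal N$ has a finite trace and that $A_j\in\mathcal N$.

\emph{Step 2: the flow.} Following \cite{J}, we put, for $0\le t\le\beta$ and $\epsilon>0$,
\begin{gather*}
A(\xi,\eta,t)=T\bigl(e^{(\xi+i\eta)\cdot x-t|x|^2/2}\bigr),\qquad
\Phi(\xi,t)=\int\Psi(A)\,d\gamma_{(\beta-t)/q}(\eta),\\
I(t)=\int\bigl(\epsilon+\Phi(\xi,t)\bigr)^{p/q}\,d\gamma_{t/p}(\xi).
\end{gather*}
The function $\Psi(A)$ and its derivatives up to order two are $O(e^{C|\xi|})$, uniformly in $\eta$ and $t$. Hence $I$ is continuous on $[0,\beta]$, and we may differentiate under the integral signs in $(0,\beta)$. Let $\Delta_\xi,\Delta_\eta$ denote Euclidean Laplacians, and put $\mathcal L=\partial_t+\frac1{2p}\Delta_\xi$. Then
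\[
I'(t)=\int\mathcal L(\epsilon+\Phi)^{p/q}\,d\gamma_{t/p},\qquad
\mathcal L\Phi=\int\Bigl(\partial_t+\frac1{2p}\Delta_\xi-\frac1{2q}\Delta_\eta\Bigr)\Psi(A)\,d\gamma_{(\beta-t)/q}.
\]
We have $\partial_{\eta_j}A=i\partial_{\xi_j}A$, $\Delta_\eta A=-\Delta_\xi A$ and $\partial_tA=-\frac12\Delta_\xi A$. In the chain rule, the term $\Psi'(A)[\Delta_\xi A]$ therefore has the coefficient $-\frac12+\frac1{2p}+\frac1{2q}=0$. Since $p/q=p-1$, what remains is
\[
\mathcal L\Phi=\frac1{2p}\sum_{j=1}^d\int D(A,\partial_{\xi_j}A)\,d\gamma_{(\beta-t)/q}\ \ge0 .
\]
By \eqref{eq:hess} and the Cauchy--Schwarz inequality, $(1-\frac pq)|\nabla_\xi\Phi|^2\le2p\,\Phi\,\mathcal L\Phi$. Consequently
\[
\mathcal L(\epsilon+\Phi)^{p/q}=\frac pq(\epsilon+\Phi)^{\frac pq-2}\Bigl[(\epsilon+\Phi)\,\mathcal L\Phi-\frac1{2p}\Bigl(1-\frac pq\Bigr)|\nabla_\xi\Phi|^2\Bigr]\ge0 .
\]
Thus $I(0)\le I(\beta)$. As $\epsilon\to0$, $I(0)$ tends to the $p$-th power of the left side of \eqref{eq:loc}, while $I(\beta)$ tends to
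\[
\int\bigl\|T\bigl(e^{\xi\cdot x-\beta|x|^2/2}\bigr)\bigr\|_q^p\,d\gamma_{\beta/p}(\xi).
\]
The substitution $\xi=\beta u$ turns this into the $p$-th power of the right side.
\end{proof}

\begin{remark}
For $\mathcal N=\mathbb C$, Proposition \ref{prop:loc} is a reformulation of Beckner's hypercontractive estimate for the Hermite semigroup at the imaginary parameter $i\sqrt{p-1}$ \cite{Be}.
\end{remark}

\section{The local inequality}\label{sec:local}

In this section $G$ is an arbitrary Lie group of dimension $n$. We identify $\g$ with $\R^n$ and put $U_\delta=\exp\{X:|X|<\delta\}$. Near $e$ we use the coordinate $x=\log g$, so that $e^{i\eta\cdot x}$ and $w_{\beta,u}$ become functions on $U_\delta$. In these coordinates the Haar measure is $j(x)\,dx$ with $j$ smooth, and we normalize $j(0)=1$. The number $\delta_0>0$ is fixed and sufficiently small. Constants $C$ depend only on $G$, the coordinates and $p$.

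\subsection{Frequency translations}

\begin{lemma}\label{lem:wave}
For all $0<\rho\le\delta_0$ and $\eta\in\R^n$ there is a smooth positive definite function $m$ on $G$ such that $m(e)=1$ and
\[
\bigl|m(\exp Y)-e^{i\eta\cdot Y}\bigr|\le C\rho\,(1+\rho|\eta|)^2\,(1+|Y|/\rho)^2\qquad\text{for all }Y\in\g .
\]
\end{lemma}

\begin{proof}
Fix a nonzero, real, even function $\chi\in C_c^\infty(\g)$ supported in the unit ball. Let $R=\rho^{1/2}$ and $a(\exp Z)=c\,\chi(Z/R)$, where $c\asymp R^{-n/2}$ is chosen so that $\|a\|_2=1$. We take $m=m_\psi$ with $\psi=a\,e^{i\eta\cdot x}$. If $|Y|>R$, the left side is at most $2\le2\rho(|Y|/\rho)^2$.

Let $|Y|\le R$. We use \eqref{eq:wigner} with $g=\exp Y$ and $z=\exp Z$, where the integrand vanishes unless $|Z|\le2R$. Replacing $Y$ by $-Y$ exchanges the points $\tau(g)z$ and $\tau(g)^{-1}z$. The amplitude of the integrand is therefore even in $Y$, and its phase is odd in $Y$. Taylor's formula and the Baker--Campbell--Hausdorff formula give
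\begin{align*}
a\bigl(\tau(g)z\bigr)\,a\bigl(\tau(g)^{-1}z\bigr)&=a(z)^2+O(R^{-n-2}|Y|^2),\\
\log\bigl(\tau(g)z\bigr)-\log\bigl(\tau(g)^{-1}z\bigr)&=Y+\tfrac12[Y,Z]+O(R^2|Y|).
\end{align*}
Hence
\[
e^{-i\eta\cdot Y}m(g)=\int a(\exp Z)^2\,e^{\frac i2\eta\cdot[Y,Z]}\,j(Z)\,dZ+O\bigl(R^{-2}|Y|^2+R^2|\eta||Y|\bigr).
\]
Expand the exponential under the integral to first order. The constant term contributes $1$, and the remainder contributes $O(R^2|\eta|^2|Y|^2)$. The linear term is odd in $Z$, so we may replace $j$ in it by $j-1=O(R)$. It then contributes $O(R^2|\eta||Y|)$. Since $R^2=\rho$, the total error is at most a constant times
\[
\rho\Bigl(\frac{|Y|^2}{\rho^2}+\rho|\eta|\,\frac{|Y|}\rho+(\rho|\eta|)^2\,\frac{|Y|^2}{\rho^2}\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mod}
For all $h\in C_c(U_{\delta_0})$, $0<\rho\le\delta_0$ and $u,\eta\in\R^n$,
\begin{equation}\label{eq:mod}
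\|\widehat h\|_q\le\bigl\|(e^{i\eta\cdot x}h)^\wedge\bigr\|_q+C\rho\,(1+\rho|\eta|)^2\,\bigl\|(1+|x-u|/\rho)^2h\bigr\|_p .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $|u|\le\delta_0$, because projecting $u$ onto this ball does not increase $|x-u|$ on $\supp h$. Write $g=\exp x\in U_{\delta_0}$ as $g=\exp(u)\exp(Y)$. Then
\begin{equation}\label{eq:chart}
|Y|\asymp|x-u|,\qquad x=u+D_uY+O(|Y|^2),
\end{equation}
where the linear maps $D_u$ and their inverses are bounded uniformly in $u$. Let $m$ be the function of Lemma \ref{lem:wave} for the frequency $-D_u^{\mathsf T}\eta$, and put $m_1(g)=e^{-i\eta\cdot u}\,m(\exp(-u)g)$. Since $|\eta||Y|^2=\rho\cdot\rho|\eta|\cdot(|Y|/\rho)^2$, we obtain
\[
\bigl|m_1(g)-e^{-i\eta\cdot x}\bigr|\le C\rho\,(1+\rho|\eta|)^2(1+|x-u|/\rho)^2 .
\]
Now split
\[
h=m_1\,e^{i\eta\cdot x}h+\bigl(e^{-i\eta\cdot x}-m_1\bigr)e^{i\eta\cdot x}h .
\]
The first term is estimated by translation invariance and \eqref{eq:pd}. The second is estimated by the inequality in (F1).
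\end{proof}

\subsection{Induction on scales}

\begin{theorem}\label{thm:local}
Let $G$ be a Lie group of dimension $n$, and let $1<p<2$. There are $\delta_0,C>0$ such that
\[
B_p^{\,n}\le H_p(G;U_\delta)\le B_p^{\,n}+C\delta\qquad\text{for }0<\delta\le\delta_0 .
\]
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:lower}. For the upper bound, let $f\in C_c(U_\delta)$ and put
\[
J(\beta):=\Bigl(\int_{\R^n}\bigl\|(w_{\beta,u}f)^\wedge\bigr\|_q^p\,du\Bigr)^{1/p}.
\]

\emph{Step 1: one scale.} Let $h\in C_c(U_{\delta_0})$ and $\beta=\rho^{-2}$, where $\rho\le\delta_0$. We take the $L^q(\gamma_{\beta/q})$-norm of \eqref{eq:mod} in the variable $\eta$. The norm of $(1+\rho|\eta|)^2$ does not depend on $\rho$. To the first term on the right we apply Proposition \ref{prop:loc} with $Tm=\lambda(mh)\Delta^{1/q}$, which is bounded by (F1). This gives, for every $u$,
\begin{equation}\label{eq:onestep}
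\|\widehat h\|_q\le\Bigl(\int\bigl\|(w_{\beta,v}h)^\wedge\bigr\|_q^p\,dv\Bigr)^{1/p}+C\rho\,\bigl\|(1+|x-u|/\rho)^2h\bigr\|_p .
\end{equation}

\emph{Step 2: iteration.} The choice $h=f$, $u=0$, $\rho=\delta$ yields
\[
\|\widehat f\|_q\le J(\delta^{-2})+C\delta\|f\|_p .
\]
Next let $\beta=\rho^{-2}\ge\delta^{-2}$, choose $h=w_{\beta,u}f$, and take the $L^p(du)$-norm of \eqref{eq:onestep}. By \eqref{eq:semigroup}, the first term on the right becomes $J(2\beta)$. The integral $\int(1+|x-u|/\rho)^{2p}\,w_{\beta,u}(x)^p\,du$ does not depend on $x$ or $\beta$. Hence
\[
J(\beta)\le J(2\beta)+C\beta^{-1/2}\|f\|_p .
\]
Summing over $\beta=2^k\delta^{-2}$, $k\ge0$, we find
\begin{equation}\label{eq:summed}
\|\widehat f\|_q\le\limsup_{\beta\to\infty}J(\beta)+C\delta\|f\|_p .
\end{equation}

\emph{Step 3: the limit.} Put $e_\beta(u)=\|w_{\beta,u}f\|_p^p$. Then $\int e_\beta\,du=\|f\|_p^p$. As $\beta\to\infty$, the functions $e_\beta$ converge pointwise to $e_\infty=|f\circ\exp|^p\,j$, extended by zero outside the ball $|u|<\delta$. For $\beta\ge1$ they are dominated by one integrable function, since $f$ is bounded and has compact support. By (F1), the integrand of $J(\beta)^p$ is at most $e_\beta$.

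Let $|u|<\delta$ and $\varepsilon=\beta^{-1/2}$. We contract along $L=\{e\}$, so that $G_0=\R^n$. By \eqref{eq:chart} and dominated convergence, the left translate $g\mapsto(w_{\beta,u}f)(\exp(u)g)$ is asymptotic to the function $X\mapsto f(\exp u)\,w_{1,0}(D_uX)$. This is a multiple of a real Gaussian, so it gives equality in \eqref{eq:BB}. By Lemma \ref{lem:contr},
\[
\limsup_{\beta\to\infty}\bigl\|(w_{\beta,u}f)^\wedge\bigr\|_q^p\le B_p^{np}\,e_\infty(u).
\]
For $|u|\ge\delta$ the same holds because $e_\beta(u)\to0$. The reverse Fatou lemma now gives $\limsup J(\beta)\le B_p^n\|f\|_p$. Together with \eqref{eq:summed}, this proves the theorem.
\end{proof}

\subsection{The graded case}

\begin{corollary}\label{cor:graded}
If $G$ is a graded nilpotent Lie group of topological dimension $n$, then $H_p(G)=B_p^{\,n}$. In particular, $H_p(\Heis_k)=B_p^{2k+1}$ for all $1<p<2$.
\end{corollary}

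\begin{proof}
The dilations are automorphisms, and every compact set is mapped into $U_\delta$ by some dilation. Hence $H_p(G)=H_p(G;U_\delta)$ for every $\delta$. Let $\delta\to0$ in Theorem \ref{thm:local}.
\end{proof}

\section{The global inequality}\label{sec:global}

In this section we treat groups which need not have dilations. On solvable groups we localize in one direction at a time, along a character. The semisimple case is then reduced to the solvable one.

\subsection{The solvable case}

\begin{theorem}\label{thm:solv}
If $G$ is a connected, simply connected solvable Lie group of dimension $n$, then $H_p(G)=B_p^{\,n}$ for all $1<p<2$.
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:lower}. We prove the upper bound by induction on $n$, the case $n=0$ being trivial. Choose a nonzero continuous homomorphism $\chi:G\to\R$, taking $\chi=\log\Delta$ if $G$ is not unimodular. The kernel $N$ is normal, so its modular function is $\Delta|_N=1$. Choose $X\in\g$ with $\chi(\exp tX)=t$. Then $(t,y)\mapsto\exp(tX)y$ is a diffeomorphism $\R\times N\to G$, under which $dg=dt\,dy$. In particular, $N$ is connected, simply connected and solvable.

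Let $f\in C_c(G)$ and $f_u(y)=f(\exp(uX)y)$. The characters $e^{\pm i\eta\chi}$ are positive definite, so \eqref{eq:pd} gives $\|(e^{i\eta\chi}f)^\wedge\|_q=\|\widehat f\|_q$. We apply Proposition \ref{prop:loc} with $d=1$ and $Tm=\lambda((m\circ\chi)f)\Delta^{1/q}$, and obtain
\[
\|\widehat f\|_q^p\le\int_\R\bigl\|\bigl((w_{\beta,u}\circ\chi)f\bigr)^\wedge\bigr\|_q^p\,du\qquad\text{for every }\beta>0 .
\]
The contraction along $N$ is the unimodular group $G_0=\R\times N$. With $\varepsilon=\beta^{-1/2}$, the function $g\mapsto((w_{\beta,u}\circ\chi)f)(\exp(uX)g)$ is asymptotic to $w_{1,0}\otimes f_u$. On $G_0$ we have
\[
\|(w_{1,0}\otimes f_u)^\wedge\|_q=B_p\,\|\widehat{f_u}\|_q\le B_p\,H_p(N)\,\|f_u\|_{L^p(N)} .
\]
The integrands are dominated as in Step 3 of the proof of Theorem \ref{thm:local}. Lemma \ref{lem:contr} and the reverse Fatou lemma therefore give $\|\widehat f\|_q\le B_pH_p(N)\|f\|_p$. This completes the induction.
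\end{proof}

\subsection{The semisimple case}

\begin{theorem}\label{thm:ss}
Let $G$ be a unimodular Lie group. Suppose that $G=SK$ and $S\cap K=\{e\}$, where $K$ is a compact subgroup and $S$ is a closed, connected, simply connected solvable subgroup. Then
\[
H_p(G)=B_p^{\dim G/K}\qquad\text{for all }1<p<2 .
\]
In particular, this holds for every connected semisimple Lie group with finite centre, with $K$ a maximal compact subgroup.
\end{theorem}

Step 2 below adapts the slicing argument used for Young's inequality in \cite{KR,Sa}.

\begin{proof}
The last assertion follows from the first by the Iwasawa decomposition. Put $d=\dim S=\dim G/K$. In this proof $\Delta$ is the modular function of $S$, $dx$ is a left Haar measure on $S$, and $dk$ is the Haar probability measure on $K$. Since $G$ is unimodular, its Haar measure can be normalized so that
\begin{equation}\label{eq:haar}
\int_Gv\,dg=\int_K\int_Sv(xk)\,dx\,dk=\int_K\int_Sv(kx)\,\Delta(x)^{-1}dx\,dk .
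\end{equation}

\emph{Step 1: the lower bound.} The contraction along $K$ is the unimodular group $G_0=\R^d\rtimes K$. Let $h(X,k)=w(X)$, where $w$ is a $K$-invariant real Gaussian. For $K$-invariant functions of $X$, convolution on $G_0$ is Euclidean convolution. Hence the equality case of \eqref{eq:ALT} gives $\|\widehat h\|_q=\|\widehat w\|_q=B_p^d\|h\|_p$. Approximating $h$ by compactly supported functions and using Lemma \ref{lem:contr}, we get $H_p(G)\ge B_p^d$.

\emph{Step 2: a convolution inequality.} For a function $v$ on $G$ write $v_k(x)=v(xk)$, $x\in S$. For $2\le s<\infty$ let $\mathcal X_s=L^{s'}(K;\F L^s(S))$, regarded as a space of distributions on $G$, with norm
\[
\|v\|_{\mathcal X_s}=\Bigl(\int_K\|\widehat{v_k}\|_s^{s'}\,dk\Bigr)^{1/s'} .
\]
Then $\mathcal X_2=L^2(G)$. Fix $f\in C_c^\infty(G)$ and put $M=B_p^d\|f\|_p$. Theorem \ref{thm:solv} gives $\|f\|_{\mathcal X_q}\le M$. We claim that
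\begin{equation}\label{eq:young}
\|v*f\|_{\mathcal X_r}\le M\,\|v\|_{\mathcal X_s}\qquad\text{whenever }\ \frac1r=\frac1s+\frac1q\le\frac12 .
\end{equation}
By density it suffices to take $v\in C_c^\infty(G)$. Put $f_{l,k}(x)=f(l^{-1}xk)$. By \eqref{eq:haar},
\[
(v*f)_k=\int_Kv_l*f_{l,k}\,dl,
\]
where the convolution on the right is that of $S$. Let
\[
E_0(l,k)=\int_S|f_{l,k}|^p\,dx,\qquad E_1(l,k)=\int_S|f_{l,k}|^p\,\Delta^{-1}dx,\qquad \nu(l)=\|\widehat{v_l}\|_s .
\]
By \eqref{eq:haar}, $\int E_0\,dk=\int E_1\,dl=\|f\|_p^p$. Since $\frac1s+\frac1{r'}=\frac1p$, H\"older's inequality on $S$ gives $\|\Delta^{-1/s}f_{l,k}\|_p\le E_1^{1/s}E_0^{1/r'}$. We now use (F2), Theorem \ref{thm:solv}, and H\"older's inequality on $K$ with the exponents $s,r',q$:
\begin{align*}
\bigl\|((v*f)_k)^\wedge\bigr\|_r&\le B_p^d\int_KE_1^{1/s}\,\bigl(E_0\,\nu^{s'}\bigr)^{1/r'}\,\nu^{s'/q}\,dl\\
&\le B_p^d\,\|f\|_p^{p/s}\Bigl(\int_KE_0\,\nu^{s'}\,dl\Bigr)^{1/r'}\|\nu\|_{s'}^{s'/q}.
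\end{align*}
Taking the $L^{r'}(dk)$-norm proves \eqref{eq:young}. The same bounds hold for $f^*$, because $\|f^*\|_p=\|f\|_p$.

\emph{Step 3: the upper bound.} Write $q/2=m+\theta$, with an integer $m\ge1$ and $0\le\theta<1$. Let $v=f*f^**f*\cdots$ be the alternating convolution with $m$ factors. By Step 2,
\[
\|v\|_{\mathcal X_{q/m}}\le M^m .
\]
Let $b$ be the next factor in the alternating sequence, and put $P=(\lambda(b)\lambda(b)^*)^{1/2}$. Then $P$ is $|\lambda(f)|$ or $|\lambda(f)^*|$, and $\lambda(v)^*\lambda(v)=P^{2m}$. Since $\omega$ is a trace,
\begin{equation}\label{eq:frac}
\|\lambda(v)P^\theta\|_{L^2(\M)}^2=\omega(P^q)=\|\widehat f\|_q^q .
\end{equation}

For $\epsilon>0$, consider the analytic family of operators
\[
T_zh=\lambda(h)\,P^z\,\mathbf 1_{[\epsilon,\infty)}(P),\qquad 0\le\operatorname{Re}z\le1,
\]
with values in $L^2(\M)$. For $\operatorname{Re}z=0$ they are contractions on $\mathcal X_2$. Define $s_1$ by $\frac1{s_1}=\frac12-\frac1q$. For $\operatorname{Re}z=1$ and $h\in\mathcal X_2\cap\mathcal X_{s_1}$, inequality \eqref{eq:young} gives
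\[
\|T_zh\|_2\le\|\lambda(h)P\|_2=\|h*b\|_{L^2(G)}\le M\,\|h\|_{\mathcal X_{s_1}} .
\]
By (F3), reiteration and the interpolation of Bochner spaces \cite{BL}, we have $[\mathcal X_2,\mathcal X_{s_1}]_\theta=\mathcal X_{q/m}$ isometrically, because $\frac12-\frac\theta q=\frac mq$. Stein's interpolation theorem yields $\|T_\theta v\|_2\le M^{\theta+m}=M^{q/2}$. Letting $\epsilon\to0$ and using \eqref{eq:frac}, we conclude that $\|\widehat f\|_q\le M$.
\end{proof}

\begin{example}
For $G=\mathrm{SL}(2,\R)$ the global constant is $B_p^2$, while the local constants tend to $B_p^3$. For $\mathrm{SU}(2)$ the global constant is $1$, and the local constants again tend to $B_p^3$. For the $ax+b$ group both values are $B_p^2$.
\end{example}

\section{Applications}\label{sec:appl}

We close with two consequences of the sharp constants.

\subsection{Schatten norms of Weyl operators}

For $\hbar\ne0$ and $(y,\xi)\in\R^{2k}$, let $\rho_\hbar(y,\xi)=e^{2\pi i(\hbar\,y\cdot D+\xi\cdot X)}$ on $L^2(\R^k)$, where $D=(2\pi i)^{-1}\nabla$. Put $W_\hbar(f)=\int f\rho_\hbar$. In the normalization of \cite{Fo}, $W_1(\widehat\sigma)$ is the Weyl quantization of the symbol $\sigma$. We denote the Schatten norm by $\|\cdot\|_{S^q}$.

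\begin{theorem}
For $1<p<2$ and $f\in L^p(\R^{2k})$,
\[
\|W_1(f)\|_{S^q}\le B_p^{2k}\,\|f\|_p,
\]
and the constant is best possible.
\end{theorem}

\begin{proof}
We may assume $f\in C_c(\R^{2k})$. Let $\varphi$ be a modulated Gaussian on $\R$ such that $\widehat\varphi(-\hbar)$ is centred at $\hbar=1$, normalized by $\|\widehat\varphi\|_q=1$. Then $\|\varphi\|_p=B_p^{-1}$. The Plancherel measure of $\Heis_k$ is $|\hbar|^k\,d\hbar$, so Corollary \ref{cor:graded}, applied to $f\otimes\varphi$, gives
\[
\int_\R|\widehat\varphi(-\hbar)|^q\,\|W_\hbar(f)\|_{S^q}^q\,|\hbar|^k\,d\hbar\le\bigl(B_p^{2k}\|f\|_p\bigr)^q .
\]
The operator $W_\hbar(f)$ is strongly continuous in $\hbar$, so its Schatten norm is lower semicontinuous. The inequality follows when the width of $\widehat\varphi$ tends to zero.

For sharpness, take $f(z)=e^{-\pi a|z|^2}$ with $a>\frac12$. By Mehler's formula, the eigenvalues of $W_1(f)$ are $(a-\frac12)^{|\alpha|}(a+\frac12)^{-|\alpha|-k}$, $\alpha\in\mathbb N_0^k$. Thus
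\[
\|W_1(f)\|_{S^q}=\bigl((a+\tfrac12)^q-(a-\tfrac12)^q\bigr)^{-k/q},\qquad\|f\|_p=(pa)^{-k/p},
\]
and the quotient tends to $B_p^{2k}$ as $a\to\infty$.
\end{proof}

\subsection{The entropic uncertainty principle}

The next result extends the inequality of Hirschman and Beckner \cite{Be}. It applies in particular to all simply connected nilpotent groups, for which $K=\{e\}$.

\begin{theorem}
Let $G$ and $K$ be as in Theorem \ref{thm:ss}. If $f\in C_c(G)$, $\|f\|_2=1$ and $a=\lambda(f)$, then
\[
-\int_G|f|^2\log|f|^2\,dg-\omega\bigl(|a|^2\log|a|^2\bigr)\ \ge\ \dim(G/K)\,\log\frac e2,
\]
where the second entropy may equal $+\infty$.
\end{theorem}

\begin{proof}
The inequality $\log\|\widehat f\|_q\le\dim(G/K)\log B_p+\log\|f\|_p$ becomes an equality at $p=2$. We take right derivatives with respect to $1/p$ at $\frac12$. The derivative of $\log\|f\|_p$ is $-\int|f|^2\log|f|^2$, and that of $\log B_p$ is $\log2-1$. By \eqref{eq:ALT}, $\|\widehat f\|_q^q=\int t^{q/2-1}d\mu$ for a compactly supported probability measure $\mu$. By monotone convergence, the derivative of $\log\|\widehat f\|_q$ is $\int\log t\,d\mu=\omega(|a|^2\log|a|^2)$. The assertion follows.
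\end{proof}

\end{document}
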